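\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\len}{\lambda}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
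\newcommand{\cle}{\preccurlyeq}

\title{An asymptotic formula for Betti numbers over local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative noetherian local ring with residue field $k$, and suppose that $R$ is not a complete intersection. Although the Poincar\'e series of $k$ can be transcendental, we prove that $\beta_n(k)\sim\gamma n^{d-1}\rho^n$ for an integer $d\geq1$ and real numbers $\gamma>0$ and $\rho>1$. We also prove that $\beta_n(M)/\beta_n(k)$ converges for every finitely generated module $M$, with an error bound that is uniform in $M$. When the limit is not zero, the Betti numbers of $M$ eventually increase and all high syzygies of $M$ have full support. This settles a conjecture of Avramov and a question of Beck and Leamer for modules of maximal growth over arbitrary local rings, and for all modules over dominant local rings.
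\end{abstract}

\maketitle

\section*{Introduction}

We fix a commutative noetherian local ring $(R,\m,k)$. For a finitely generated $R$-module $M$, we write $\beta_n(M)$ for its $n$th Betti number and $\Omega_n(M)$ for its $n$th syzygy in a minimal free resolution. We write $\kappa(M)$ for the total length of the Koszul homology of $M$ on a minimal generating set of $\m$. The curvature of $M$ is $\curv(M):=\limsup\beta_n(M)^{1/n}$. The number $\rho:=\curv(k)$ is finite, and it exceeds $1$ precisely when $R$ is not a complete intersection \cite[Corollary 8.2.2]{Av98}.

The following theorem combines Proposition \ref{prop:k} and Theorem \ref{thm:main}.

\begin{thm}\label{intro:main}
Suppose that $R$ is not a complete intersection.
\begin{enumerate}[(a)]
\item There are an integer $d\geq1$ and a real number $\gamma>0$ such that
\[
\lim_{n\to\infty}\frac{\beta_n(k)}{n^{d-1}\rho^n}=\gamma .
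\]
\item For every finitely generated module $M$ the limit $\alpha(M):=\lim\beta_n(M)/\beta_n(k)$ exists. Moreover, there is a sequence $\eta_n\to0$, depending only on $R$, with
\[
\left|\frac{\beta_n(M)}{\beta_n(k)}-\alpha(M)\right|\leq\eta_n\,\kappa(M)\qquad\text{for all $M$ and $n$.}
\]
\end{enumerate}
\end{thm}

Serre and Kaplansky asked whether the series $\sum\beta_n(k)t^n$ is always rational, and Anick \cite{An82a} showed that it is not. Part (a) says that, to leading order, its coefficients nevertheless behave like those of a rational function with a single dominant pole. In particular $\beta_{n+1}(k)/\beta_n(k)$ converges.

We say that $M$ has \emph{maximal growth} if $\alpha(M)>0$, that is, if $\beta_n(M)$ is not $o(\beta_n(k))$. Every non-zero module of the form $\m N$ has maximal growth. When $d=1$, so does every module of curvature $\rho$; see Proposition \ref{prop:which}. The next statement is part of Corollary \ref{cor:syz}.

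\begin{cor}\label{intro:cor}
If $R$ is not a complete intersection and $M$ has maximal growth, then for all $n\gg0$ we have $\beta_{n+1}(M)>\beta_n(M)$ and $\supp(\Omega_n(M))=\spec(R)$. In particular $\dim(\Omega_n(M))=\dim(R)$ for all $n\gg0$.
\end{cor}

Our starting point was the following question of Beck and Leamer \cite[Question 3]{BL}. Related questions are studied in \cite{CKST,DHN}.

\begin{question}\label{Q}
Does the sequence $\dim(\Omega_n(M))$ stabilize?
\end{question}

They proved that it does when $R$ is equidimensional and $M$ satisfies the conclusion of the following conjecture of Avramov, recorded in \cite[Conjecture 4]{BL}.

\begin{conj}\label{C}
The sequence $\beta_n(M)$ is non-decreasing from some point on.
\end{conj}

The conjecture is known over complete intersections \cite{AGP}, over Golod rings \cite{Le}, and over several further classes of rings \cite{Ch,Su94,Su98}. Those results rely on special features of the ring, most often a rational expression for its Poincar\'e series. Section 4.3 of \cite{Av98} collects the problems that arise without such hypotheses. For arbitrary $R$, Kimura \cite{Ki} recently proved that the ratios $\beta_{n+1}(M)/\beta_n(M)$ eventually lie between two positive constants when $M$ has infinite projective dimension. We know of no earlier proof that these ratios converge over an arbitrary ring, even for $M=k$.

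Corollary \ref{intro:cor} settles Question \ref{Q} and Conjecture \ref{C} for modules of maximal growth, with no equidimensionality hypothesis. It follows that both hold for all modules over the dominant rings of Takahashi \cite{Ta}, a class containing Burch rings and rings with quasi-decomposable maximal ideal; see \cite{KT} for more examples. We do not decide either problem for modules with $\alpha(M)=0$.

The proof has three steps. First, tensoring repeatedly with averages of syzygies of $k$ determines the partial sums of the sequence $\beta_n(k)\rho^{-n}$. This step is in the spirit of Gerko's bound on Tor-independent modules \cite{Ge}. It sharpens the divergence of the Poincar\'e series at its radius of convergence, which goes back to Anick \cite{An82b}. Second, an inequality between consecutive deviations rules out oscillation. Its proof adapts an argument of F\'elix and Halperin on Gottlieb groups \cite{FH}; compare \cite{FHT}. We apply the inequality by extracting a binomial factor, a device from local limit theorems \cite{Mc}. Third, we pass from $k$ to $M$ by taking initial monomials over $\Ext_R(k,k)$.

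\section*{Results}

Until further notice $R$ is not a complete intersection. We put $r:=1/\rho$, so that $0<r<1$. Length is denoted by $\len$. We let $e$ be the embedding dimension of $R$, let $K$ be the Koszul complex on a minimal generating set of $\m$, and let $G$ be a minimal free resolution of $k$.

For a power series $f=\sum f_nz^n$ we set
\[
f_{<a}:=\sum_{n<a}f_nz^n,\qquad f_{\geq a}:=f-f_{<a},\qquad f[a]:=\sum_{n<a}f_n .
\]
We write $f\cle g$ if $f_n\leq g_n$ for all $n$. The following consequence of dominated convergence will be used several times.

\begin{fact}\label{fact:conv}
Let $d\geq1$ and let $u(z)$ have radius of convergence greater than $1$. If $f_n=O(n^{d-1})$, then $(uf)_n=O(n^{d-1})$. If $f_n/n^{d-1}\to L$, then $(uf)_n/n^{d-1}\to u(1)L$. The latter convergence is uniform in families, provided that $f_n/(n+1)^{d-1}$ is uniformly bounded and uniformly convergent, and that the numbers $|u_n|$ are dominated by the coefficients of one series of radius greater than $1$.
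\end{fact}

A \emph{minimal complex} is a complex $F$ of finitely generated free $R$-modules with $F_n=0$ for $n<0$ and $\partial F\subseteq\m F$. We call it \emph{admissible} if each $\HH_n(F)$ has finite length. Define
\[
b_F:=\sum_n\rank(F_n)\,r^nz^n,\qquad h_F:=\sum_n\len(\HH_n(F))\,r^nz^n,\qquad c:=b_G .
\]
Thus $c_n=\beta_n(k)r^n$, and $c$ has radius of convergence $1$. We write $F_{<a}$ for the subcomplex formed by the terms of degree less than $a$, and $F_{\geq a}:=F/F_{<a}$. Tensor products of complexes are taken over $R$.

\begin{lem}\label{lem:basic}
Let $F$ be admissible, and put $b=b_F$, $h=h_F$ and $D^a:=(c_{<a}h)_{\geq a-1}$.
\begin{enumerate}[(a)]
\item If $F'$ is a minimal complex, then $F\otimes F'$ is admissible, $b_{F\otimes F'}=b\,b_{F'}$, and $h_{F\otimes F'}\cle h\,b_{F'}$.
\item We have $b\cle hc$.
\item For $a\geq0$ we have $h_{F\otimes G_{<a}}\cle b_{<a}+D^a$ and $h_{F\otimes G_{\geq a}}\cle b_{\geq a}+zD^a$.
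\end{enumerate}
\end{lem}

\begin{proof}
For (a), filter $F\otimes F'$ by the subcomplexes $F\otimes F'_{<a}$. The successive quotients are direct sums of shifts of $F$, and the filtration is finite in each degree. The complex $F\otimes G$ is quasi-isomorphic to $F\otimes k$, which has zero differential. Hence $h_{F\otimes G}=b$, and (b) follows from (a).

For (c), use the homology sequence of
\[
0\to F\otimes G_{<a}\to F\otimes G\to F\otimes G_{\geq a}\to0 .
\]
The complex on the right vanishes in degrees below $a$. Thus $\HH_n(F\otimes G_{<a})$ embeds in $\HH_n(F\otimes G)$ for $n\leq a-2$. For $n\geq a-1$ we use the bound $h_{F\otimes G_{<a}}\cle c_{<a}h$ from (a). For $n\geq a$ the length of $\HH_n(F\otimes G_{\geq a})$ is at most $\len(\HH_n(F\otimes G))+\len(\HH_{n-1}(F\otimes G_{<a}))$. Since $r<1$, this gives the second inequality.
\end{proof}

We need to take averages and limits of complexes, and it is enough to do so numerically. Consider the pairs $(\sum_it_ib_{F^i},\,h)$, where the sum is finite, the complexes $F^i$ are admissible, the $t_i$ are non-negative real numbers, and $\sum_it_ih_{F^i}\cle h$. We call a pair of power series \emph{attainable} if it lies in the closure of the set of these pairs under coefficientwise convergence.

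With $D^a$ defined from $h$ as in Lemma \ref{lem:basic}, every attainable pair $(b,h)$ satisfies
\begin{equation}\label{eq:three}
b\cle hc,\qquad b\,c_{<a}\cle(b_{<a}+D^a)c,\qquad b\,c_{\geq a}\cle(b_{\geq a}+zD^a)c .
\end{equation}
Indeed, for the pair $(b_F,h_F)$ these follow by applying Lemma \ref{lem:basic}(b) to $F$, $F\otimes G_{<a}$ and $F\otimes G_{\geq a}$, and then using part (c). The inequalities are linear in $(b,h)$ and monotone in $h$, and each coefficient involves only finitely many coefficients of $b$ and $h$. They therefore extend to attainable pairs.

Since $c[a]$ grows subexponentially, we can fix integers $S_\nu\to\infty$ such that
\begin{equation}\label{eq:S}
c[S_\nu+\nu]/c[S_\nu]\to1\qquad\text{as }\nu\to\infty .
\end{equation}

\begin{lem}\label{lem:compare}
Let $(b,h)$ be attainable, with $h$ a polynomial of degree at most $e$. Then the limit $\theta(b):=\lim_{z\to1^-}b(z)/c(z)$ exists, and for all $a\geq1$ we have
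\[
\bigl|\,b[a]-\theta(b)\,c[a]\,\bigr|\leq h(1)\bigl(c[a]-c[a-e-1]\bigr).
\]
\end{lem}

\begin{proof}
For $0<z<1$ the first inequality in \eqref{eq:three} shows that $f(z):=b(z)/c(z)$ is at most $h(1)$. Dividing the other two by $c(z)$, and using $fc=b$ in the last one, gives
\[
\bigl|\,b_{<a}(z)-f(z)c_{<a}(z)\,\bigr|\leq D^a(1).
\]
As $\deg h\leq e$, only the $c_j$ with $a-e-1\leq j<a$ occur in $D^a$. Hence $D^a(1)\leq h(1)(c[a]-c[a-e-1])$. The desired estimate thus holds with $\theta(b)$ replaced by any limit point of $f(z)$ as $z\to1^-$. Taking $a=S_\nu+e+1$ and using \eqref{eq:S}, we see that there is only one limit point.
\end{proof}

\begin{lem}\label{lem:divide}
We have $c[a]\to\infty$. If $(b,h)$ is as in Lemma \ref{lem:compare} and $\theta(b)=0$, then the pair $(b/(1-z),h')$ is attainable, where $h'_i:=\sum_{j\geq i}h_j$.
\end{lem}

\begin{proof}
Suppose that $c(1)<\infty$, and put $\tau_a:=c(1)-c[a]$. Lemma \ref{lem:compare} applies to $(b_K,h_K)$, where $b_K=(1+rz)^e$ and $\theta(b_K)=b_K(1)/c(1)>0$. For $a>e$ it gives $\theta(b_K)\tau_a\leq h_K(1)(\tau_{a-e-1}-\tau_a)$. Then $\tau_a$ decays geometrically, which is impossible because $c$ has radius of convergence $1$.

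Next let $F$ be admissible, and fix $S\geq1$. For $0\leq a<S$ take the complex $F\otimes G_{\geq a}$, shifted down by $a$, with weight $r^a/c[S]$. The weighted sum of the series $b$ of these complexes is $b_Fg^S$, where
\[
g^S_i:=\frac1{c[S]}\sum_{a<S}c_{a+i}=\frac{c[S+i]-c[i]}{c[S]} .
\]
By Lemma \ref{lem:basic}(c), the coefficient of $z^i$ in the weighted sum of their series $h$ is at most
\[
\frac1{c[S]}\sum_{a<S}\Bigl((b_F)_{a+i}+\sum_{j<a}c_j(h_F)_{a+i-1-j}\Bigr)
\leq\frac{b_F[S+i]}{c[S]}+\sum_{j=i}^{i+S}(h_F)_j .
\]
These expressions are linear and continuous in $(b_F,h_F)$, and monotone in $h_F$. So for any attainable pair $(b,h)$, the pair $(bg^S,h^S)$ is attainable, where
\[
h^S_i:=\frac{b[S+i]}{c[S]}+\sum_{j=i}^{i+S}h_j .
\]

Now take $(b,h)$ as in the statement, put $S=S_\nu$, and let $\nu\to\infty$ with $i$ fixed. We have $g^S_i\to1$ by \eqref{eq:S} and the first assertion. Since $\theta(b)=0$, Lemma \ref{lem:compare} gives
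\[
b[S+i]\leq b[S+i+e+1]\leq h(1)\bigl(c[S+i+e+1]-c[S+i]\bigr)=o(c[S]).
\]
Thus $(bg^S,h^S)$ converges coefficientwise to $(b/(1-z),h')$.
\end{proof}

\begin{prop}\label{prop:sums}
There are an integer $d\geq1$ and a real number $\gamma>0$ such that $(1-z)^dc(z)$ has a finite positive limit as $z\to1^-$, and
\[
c[a]=\frac{\gamma}{d}\,a^d+O(a^{d-1}).
\]
In particular $c_n=O(n^{d-1})$.
\end{prop}

\begin{proof}
Start with $(b_K,h_K)$ and apply Lemma \ref{lem:divide} for as long as $\theta$ vanishes. At least one step is possible, because $c(1)=\infty$. After $j$ steps we have an attainable pair $(b^j,h^j)$ with
\[
b^j=(1+rz)^e(1-z)^{-j},\qquad \deg h^j\leq e,\qquad h^j(1)\leq(e+1)^jh_K(1).
\]
By \eqref{eq:three} we get $(1-z)^{-j}\leq(e+1)^jh_K(1)c(z)$ for $0<z<1$. Fixing $z$ with $(1-z)(e+1)<1$ shows that $j$ is bounded. Thus the process stops at some $d\geq1$ with $\theta(b^d)>0$. This proves the first assertion.

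Define $\gamma:=(1+r)^e/((d-1)!\,\theta(b^d))$, and put $\delta_a:=c[a]-\gamma a^d/d$ and $w:=e+1$. We have $b^d[a]=\theta(b^d)\gamma a^d/d+O(a^{d-1})$ and $c[a]-c[a-w]=\delta_a-\delta_{a-w}+O(a^{d-1})$. Hence Lemma \ref{lem:compare} provides constants $C\geq2$ and $C'>0$ such that
\[
|\delta_a|\leq C(\delta_a-\delta_{a-w})+C'a^{d-1}\qquad\text{for }a>w .
\]
Replacing $|\delta_a|$ by $\delta_a$ and by $-\delta_a$ gives
\[
\delta_{a-w}\leq\frac{C-1}{C}\,\delta_a+C'a^{d-1},\qquad
-\delta_a\leq\frac{C}{C+1}\,(-\delta_{a-w})+C'a^{d-1}.
\]
Iterate the first inequality towards infinity, using that $\delta_a\leq c[a]$ and that $c[a]$ grows subexponentially. This yields $\delta_a\leq O(a^{d-1})$. Iterating the second towards zero yields $-\delta_a\leq O(a^{d-1})$.
\end{proof}

Proposition \ref{prop:sums} still allows $c_n$ to oscillate. To exclude this we use the deviations $\eps_n$ of $R$, which are the non-negative integers determined by
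\begin{equation}\label{eq:product}
\sum_n\beta_n(k)t^n=\prod_{i\text{ odd}}(1+t^i)^{\eps_i}\prod_{i\text{ even}}(1-t^i)^{-\eps_i};
\end{equation}
see \cite[Section 7.1]{Av98}. Set $x:=\sum_{n\geq1}\eps_nr^nz^n$. Take the logarithm of \eqref{eq:product} and expand each $\log(1\pm t^i)$. The terms of order at least two in $t^i$ sum to a series converging for $|t|<\sqrt r$. Therefore
\begin{equation}\label{eq:exp}
c=U\exp(x),\qquad\text{with $U$ holomorphic and without zeros on }|z|<\sqrt\rho .
\end{equation}

\begin{lem}\label{lem:mertens}
We have $\frac1n\sum_{i\leq n}ix_i\to d$. For each $j\geq1$ the coefficients of $x^j$ tend to zero.
\end{lem}

\begin{proof}
By \eqref{eq:exp} and Proposition \ref{prop:sums}, the function $x(z)+d\log(1-z)$ has a finite limit as $z\to1^-$. Let $\mu_n$ be the measure on $[0,\infty)$ with mass $x_i(1-\exp(-i/n))$ at the point $i/n$, for each $i$. Its Laplace transform at $s>0$ is
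\[
x(\exp(-s/n))-x(\exp(-(s+1)/n)),
\]
which tends to $d\log(1+1/s)$. This is the Laplace transform of the measure $\mu$ with density $d(1-\exp(-u))/u$. By the continuity theorem \cite[XIII.1, Theorem 2a]{Fe}, the distribution functions of the $\mu_n$ converge to that of $\mu$. Integrating $u/(1-\exp(-u))$ over $[0,1]$ gives the first assertion. Since $\mu$ has no atom at $1$, we also get $x_n\to0$.

For the remaining powers we use induction. Differentiation gives
\[
n(x^{j+1})_n=(j+1)\sum_{i\leq n}ix_i(x^j)_{n-i}.
\]
For fixed $L$ it follows that
\[
\frac{(x^{j+1})_n}{j+1}\leq\sum_{l<L}x_{n-l}(x^j)_l+\Bigl(\sup_{l\geq L}(x^j)_l\Bigr)\frac1n\sum_{i\leq n}ix_i .
\]
Now let $n\to\infty$ and then $L\to\infty$.
\end{proof}

The next lemma uses the following results on minimal models.

\begin{fact}\label{fact:model}
Let $R=Q/I$, where $(Q,\n)$ is a regular local ring and $I\subseteq\n^2$. There is a quasi-isomorphism $Q[Y]\to R$ of DG $Q$-algebras with the following properties \cite[Section 7.2]{Av98}. The algebra $Q[Y]$ is free strictly graded-commutative on a set $Y=\bigsqcup_{n\geq1}Y_n$, with $|Y_n|=\eps_{n+1}$, and $\partial Y\subseteq\n Q[Y]+(Y)^2$.

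Put $k[Y]:=k\otimes_QQ[Y]$ and $k[Y_{\geq n}]:=k[Y]/(Y_{<n})$. There is an integer $w$ such that, for every $n\geq2$, any product of more than $w$ classes of positive degree in $\HH(k[Y_{\geq n}])$ is zero. This is the finiteness of the weak category of the map $Q\to R$, which holds because that map has finite flat dimension \cite[Section 3]{Av99}.
\end{fact}

\begin{lem}\label{lem:dev}
There is a constant $C\geq1$ such that $\eps_n\leq C\eps_{n+1}+C$ for all $n\geq3$.
\end{lem}

\begin{proof}
We may complete $R$ and use the notation of Fact \ref{fact:model}. For a DG $Q[Y]$-module $W$, let $\Der(W)$ be the complex of $Q$-linear derivations $Q[Y]\to W$. It equals $\Hom_{Q[Y]}(\mathcal D,W)$, where the DG module of differentials $\mathcal D$ is semifree on a copy of $Y$. Hence $\Der$ preserves quasi-isomorphisms. If $W$ is a complex of $R$-modules, then $\Der(W)=\Hom_R(L,W)$, where $L:=R\otimes_{Q[Y]}\mathcal D$ is a minimal complex with $\rank L_n=\eps_{n+1}$.

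Fix $n\geq2$, and let $V$ be the image of the map
\[
\HH^n(\Der(K))\to\HH^n(\Der(k))=k^{Y_n}
\]
induced by the augmentation $K\to k$. We bound $\dim V$ from above and from below.

Let $K^Q$ be the Koszul complex on a minimal generating set of $\n$. The quasi-isomorphisms $K\leftarrow Q[Y]\otimes_QK^Q\to k[Y]$ are compatible with the augmentations. So every element of $V$ is the restriction to $Y_n$ of a chain derivation of $k[Y]$ of degree $-n$. If $s=\dim V$, we can therefore find $y_1,\dots,y_s\in Y_n$ and such derivations $\vartheta_1,\dots,\vartheta_s$ with $\vartheta_i(y_i)=1$ and $\vartheta_i(y_j)=0$ for $j\neq i$. For degree reasons the $\vartheta_i$ vanish on $Y_{<n}$, so they act on $k[Y_{\geq n}]$. In that algebra the $y_j$ are cycles, and $\vartheta_s\cdots\vartheta_1(y_1\cdots y_s)=1$. Thus $y_1\cdots y_s$ is not a boundary, and $s\leq w$.

The complex $K$ is bounded and has homology of finite length. Hence, in the derived category of $R$,
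\[
\varinjlim_j\Hom(R/\m^j,K)=\HH_0(\mathbf R\Gamma_\m K)=\HH_0(K)=k .
\]
It follows that for some $j$, independent of $n$, the surjection $R/\m^j\to k$ factors through $K$ in the derived category. So $V$ contains the reduction modulo $\m$ of the kernel of
\[
\Hom_R(L_n,R/\m^j)\to\Hom_R(L_{n+1},R/\m^j).
\]
This kernel has colength at most $\len(R/\m^j)\eps_{n+2}$. Therefore
\[
\eps_{n+1}-\len(R/\m^j)\eps_{n+2}\leq\dim V\leq w. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:smooth}
We have $c_n-c_{n-1}=o(n^{d-1})$.
\end{lem}

\begin{proof}
Put $q:=\exp(x)$. By \eqref{eq:exp} and Fact \ref{fact:conv}, there is a constant $A$ with $q_n\leq A(n+1)^{d-1}$ for all $n$, and it is enough to prove that $q_n-q_{n-1}=o(n^{d-1})$.

Let $y_n:=\frac12\min(x_n,x_{n+1})$ for $n\geq0$, and let $x':=x-(1+z)y$. The coefficients of $y$ and $x'$ are non-negative. Lemma \ref{lem:dev} gives $y_n\geq(x_n-Cr^n)/(2C\rho)$ for $n\geq3$. With $\sigma:=1/(4C\rho)$ we obtain
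\[
x'\cle(1-2\sigma)x+v,
\]
where $v$ has non-negative coefficients, $v_0=0$, and the radius of convergence of $v$ exceeds $1$.

Fix $J\geq1$. In the product $q=\exp(x')\exp((1+z)y)$, expand the second exponential and split it after $J$ terms. This gives $q=q'+p$, where
\[
q':=\exp(x')\sum_{j<J}\frac{((1+z)y)^j}{j!},\qquad p=(1+z)^Jg,
\]
and $g$ has non-negative coefficients.

We claim that $q'_n=o(n^{d-1})$. Since $(1+z)y\cle x$, we have
\[
q'\cle\sigma^{-J}\exp(x')\exp(\sigma x)\cle\sigma^{-J}\exp(v)\exp((1-\sigma)x).
\]
For every $l$ we also have $\exp((1-\sigma)x)\cle\sum_{j<l}x^j/j!+(1-\sigma)^lq$. By Lemma \ref{lem:mertens}, letting $l\to\infty$ shows that the coefficients of $\exp((1-\sigma)x)$ are $o(n^{d-1})$. The claim now follows from Fact \ref{fact:conv}.

It remains to treat $p$. Computing the coefficients of $(1-z)(1+z)^J$ gives
\[
p_n-p_{n-1}=\sum_{i=0}^{J+1}\binom{J+1}{i}\frac{J+1-2i}{J+1}\,g_{n-i}.
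\]
Fix $\delta>0$. The terms with $|J+1-2i|\leq\delta(J+1)$ contribute at most $\delta(p_n+p_{n-1})$ in absolute value. By Hoeffding's inequality, the binomial coefficients in the other terms add up to at most $2^{J+2}\exp(-\delta^2(J+1)/2)$. The largest coefficient of $(1+z)^J$ is at least $2^J/(J+1)$, so $g_l\leq(J+1)2^{-J}p_{l+\lfloor J/2\rfloor}$ for all $l$. Since $p\cle q$, these estimates and the claim give
\[
\limsup_{n\to\infty}\frac{|q_n-q_{n-1}|}{n^{d-1}}\leq A\Bigl(2\delta+4(J+1)\exp\bigl(-\delta^2(J+1)/2\bigr)\Bigr).
\]
Let $J\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{prop}\label{prop:k}
We have $\beta_n(k)\sim\gamma n^{d-1}\rho^n$.
\end{prop}

\begin{proof}
Fix $l\geq1$. Lemma \ref{lem:smooth} gives $c[n+l]-c[n]=lc_n+o(n^{d-1})$. By Proposition \ref{prop:sums} there is a constant $C$, independent of $l$, such that
\[
\bigl|\,c[n+l]-c[n]-l\gamma n^{d-1}\bigr|\leq Cn^{d-1}\qquad\text{for all }n\gg0 .
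\]
Hence $\limsup|c_n/n^{d-1}-\gamma|\leq C/l$, and $l$ is arbitrary.
\end{proof}

We come now to arbitrary modules. The Yoneda algebra $E:=\Ext_R(k,k)$ is the universal enveloping algebra of the homotopy Lie algebra of $R$, whose component of degree $i$ has dimension $\eps_i$ \cite[Section 10.2]{Av98}. Fix a homogeneous basis $\xi_1,\xi_2,\dots$ of that Lie algebra, listed in order of degree. By the Poincar\'e--Birkhoff--Witt theorem, $E$ has a basis of \emph{monomials} $\xi_1^{a_1}\xi_2^{a_2}\cdots$ in which $a_i\leq1$ whenever $\xi_i$ has odd degree. Modulo monomials with fewer factors, these multiply as in a free strictly graded-commutative algebra.

For a graded vector space $N$ we use the same letter for its normalized Hilbert series. Thus $N_n:=r^n\dim_kN^n$ and $N(z):=\sum N_nz^n$.

\begin{lem}\label{lem:sub}
Let $0<z_0<1$ and $\eta>0$. There is an integer $n_0$ with the following property. If $T$ is a graded free left $E$-module of rank $s$ with basis in degrees $0,\dots,e$, and $N\subseteq T$ is a graded submodule, then
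\[
\frac{N_n}{c_n}\geq\frac{N(z_0)}{c(z_0)}-\eta s\qquad\text{for all }n\geq n_0 .
\]
\end{lem}

\begin{proof}
Order the monomials by their number of factors, and then lexicographically. Let $\tau_1,\dots,\tau_s$ be a basis of $T$, and order the elements $u\tau_j$ first by the monomial $u$ and then by $j$. Let $I_j$ be the set of monomials $u$ such that $u\tau_j$ is the leading term of a homogeneous element of $N$. Each $I_j$ is \emph{upward closed}: if $u\in I_j$, then any monomial whose exponents are at least those of $u$ lies in $I_j$.

For a set $I$ of monomials write $I(z):=\sum_{u\in I}(rz)^{\deg u}$. Then
\[
N(z)=\sum_j(rz)^{\deg\tau_j}I_j(z).
\]
It therefore suffices to prove the inequality with $s=1$ for series of the form $(rz)^iI(z)$, where $0\leq i\leq e$ and $I$ is upward closed, with $n_0$ independent of $I$.

Let $W$ be the set of monomials in $\xi_1,\dots,\xi_l$. Choose $l$ so that $W(z_0)\geq(1-\eta/2)c(z_0)$, and put $f(z):=(I\cap W)(z)/W(z)$. Since $I(z_0)\leq(I\cap W)(z_0)+c(z_0)-W(z_0)$, we have
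\[
I(z_0)/c(z_0)\leq f(z_0)+\eta/2 .
\]
For $0<z\leq1$, the number $f(z)$ is the probability that a random monomial of $W$ lies in $I$, when its exponents are independent and the exponent of $\xi_j$ takes each allowed value $a$ with probability proportional to $(rz)^{a\deg\xi_j}$. These exponents increase stochastically with $z$, and $I$ is upward closed. Hence $f(z_0)\leq f(1)$.

The set $I$ contains every monomial whose part in $\xi_1,\dots,\xi_l$ lies in $I$. This means that $f(z)c(z)\cle I(z)$. The series $W(z)$ and $1/W(z)$ converge for $|z|<\rho$, so the coefficients of $f$ are dominated by those of one series of radius greater than $1$, independent of $I$. By Proposition \ref{prop:k} and Fact \ref{fact:conv}, we get $((rz)^ifc)_n/c_n\to r^if(1)$, uniformly in $I$. The lemma follows.
\end{proof}

The proof of the main theorem applies this one-sided estimate to two submodules of complementary size, as is done when approximating $L^2$-Betti numbers.

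\begin{thm}\label{thm:main}
For every finitely generated $R$-module $M$ the sequence $\beta_n(M)/\beta_n(k)$ has a finite limit $\alpha(M)$. There is a sequence $\eta_n\to0$, independent of $M$, such that $|\beta_n(M)/\beta_n(k)-\alpha(M)|\leq\eta_n\kappa(M)$ for all $n$.
\end{thm}

\begin{proof}
Let $F$ be a minimal free resolution of $M$, and put $X:=K\otimes F$, $h:=h_X$ and $s:=\kappa(M)$. The homology of $X$ has length $s$ and lies in degrees $0,\dots,e$. Truncations and composition series thus give a tower $0=X^0\to X^1\to\dots\to X^s=X$ in the derived category whose cones are shifts of $k$.

Applying $\Ext_R(-,k)$ to this tower gives a spectral sequence of graded left $E$-modules that converges to $\Ext_R(X,k)$ after finitely many steps. Its first page is a free module $T$ of rank $s$, with basis in degrees $0,\dots,e$ and with $T(z)=h(z)c(z)$. Let $B\subseteq Z\subseteq T$ be the submodules of eventual boundaries and of permanent cycles. The differentials raise degrees by one, so $\dim T^n-\dim Z^n=\dim B^{n+1}$. Hence
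\begin{equation}\label{eq:ZB}
T_n=Z_n+\rho B_{n+1},\qquad Z(z)-B(z)=b_X=(1+rz)^eb_F .
\end{equation}

From here on, implied constants depend only on $R$. Proposition \ref{prop:k} gives $c_{n+1}/c_n\to1$. Therefore $T_n=O(sc_n)$, and $(T_n/c_n-h(1))/s$ tends to zero uniformly in $M\neq0$. Also $B(z)\leq sc(z)$ for $0<z<1$.

Fix $0<\eta<1/2$ and put $z_0:=1-\eta$. Summing the first equation in \eqref{eq:ZB} gives $h(z_0)c(z_0)=Z(z_0)+\rho B(z_0)/z_0$. Thus
\[
\frac{Z(z_0)}{c(z_0)}+\rho\frac{B(z_0)}{c(z_0)}=h(1)+O(\eta s).
\]
For $n\geq n_0$, with $n_0$ depending only on $R$ and $\eta$, the same equation gives
\[
\frac{Z_n}{c_n}+\rho\frac{B_{n+1}}{c_{n+1}}=h(1)+O(\eta s).
\]
After enlarging $n_0$, Lemma \ref{lem:sub} bounds each term on the left of the second display from below by the corresponding term of the first, up to $O(\eta s)$. The two sums agree up to $O(\eta s)$, so the individual terms do as well. For $n>n_0$ we conclude that
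\[
\frac{(b_X)_n}{c_n}=\frac{Z(z_0)-B(z_0)}{c(z_0)}+O(\eta s).
\]
Thus the sequences $(b_X)_n/(sc_n)$ are uniformly Cauchy, and they are uniformly bounded because $(b_X)_n\leq T_n$. Finally, $b_F=(1+rz)^{-e}b_X$, and the first factor has radius of convergence $\rho>1$. Fact \ref{fact:conv} completes the proof.
\end{proof}

\begin{cor}\label{cor:syz}
Suppose that $\alpha(M)>0$. Then the following hold.
\begin{enumerate}[(a)]
\item We have $\beta_n(M)\sim\alpha(M)\gamma n^{d-1}\rho^n$ and $\beta_{n+1}(M)/\beta_n(M)\to\rho$.
\item There is an integer $n_0$, depending only on $R$ and on an upper bound for $\kappa(M)/\alpha(M)$, such that $\beta_{n+1}(M)>\beta_n(M)$ and $\supp(\Omega_n(M))=\spec(R)$ for all $n\geq n_0$.
\item For every minimal prime $\p$ of $R$ we have
\[
\lim_{n\to\infty}\frac{\len_{R_\p}(\Omega_n(M)_\p)}{\len_{R_\p}(R_\p)\,\beta_n(M)}=\frac1{1+\rho}.
\]
\end{enumerate}
\end{cor}

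\begin{proof}
Part (a) and the first assertion of (b) follow from Proposition \ref{prop:k} and Theorem \ref{thm:main}, since $\rho>1$. For a minimal prime $\p$ put $\ell_n:=\len_{R_\p}(\Omega_n(M)_\p)/\len_{R_\p}(R_\p)$. Then $\ell_n+\ell_{n+1}=\beta_n(M)$. As in \cite[Lemma 5]{BL}, it follows that $\ell_{n+2}\geq\beta_{n+1}(M)-\beta_n(M)$, which gives the rest of (b).

If $F$ is a minimal free resolution of $M$, the same relation gives
\[
\sum_n\ell_nr^nz^n=\frac{\ell_0+rz\,b_F}{1+rz}.
\]
By Fact \ref{fact:conv} we get $\ell_n/\beta_n(M)\to r/(1+r)$, which is (c).
\end{proof}

Theorem \ref{thm:main} shows that maximal growth is detected by a single inequality $\beta_n(M)>\eta_n\kappa(M)\beta_n(k)$. Here are some structural criteria. The lower bound behind part (a) is essentially due to Avramov \cite{Av96}.

\begin{prop}\label{prop:which}
A finitely generated module $M$ has maximal growth in each of the following cases:
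\begin{enumerate}[(a)]
\item $M=\m N\neq0$ for a finitely generated module $N$;
\item $k$ lies in the thick subcategory of the derived category generated by $R$ and $M$;
\item $d=1$ and $\curv(M)=\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose a linear map $\varphi\colon M\to k$ and an element $y\in N$ with $\varphi(\m y)\neq0$. Pull back the extension $0\to M\to N\to N/M\to0$ along the map $k\to N/M$ given by $y$, and push it out along $\varphi$. The middle term of the resulting extension is not annihilated by $\m$, so its class $\xi\in E^1$ is not zero. By construction, right multiplication by $\xi$ on $E^n$ factors through $\Ext^n_R(M,k)$.

We may take $\xi_1=\xi$. This multiplication is then injective on the span of the monomials that do not involve $\xi$. Their normalized Hilbert series is $c/(1+rz)$, so $\alpha(M)\geq1/(1+r)$ by Fact \ref{fact:conv}.

(b) Consider the complexes with finitely generated total homology whose Betti numbers are $o(\beta_n(k))$. Since $\beta_{n+1}(k)/\beta_n(k)\to\rho$, they form a thick subcategory. It contains $R$ but not $k$.

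(c) Suppose that $d=1$ and $\alpha(M)=0$. Let $F$ be a minimal free resolution of $\Omega_a(M)$. Then $\theta(b_{K\otimes F})=0$. The series $h_{K\otimes F}$ is a polynomial of degree at most $e$, so Lemma \ref{lem:basic}(a) gives $h_{K\otimes F}(1)\leq h_K(1)\,b_F[e+1]$. The sequence $c_n$ is bounded, so Lemma \ref{lem:compare} yields $b_F(1)\leq C\,b_F[e+1]$ with $C$ independent of $a$.

Thus the tails $\tau_a:=\sum_{n\geq a}\beta_n(M)r^n$ are finite and satisfy $\tau_a\leq C(\tau_a-\tau_{a+e+1})$. They decay geometrically, and hence $\curv(M)<\rho$.
\end{proof}

We now allow $R$ to be a complete intersection. Recall from \cite{Ta} that $R$ is \emph{dominant} if $k$ lies in the thick subcategory generated by $R$ and $X$, for every complex $X$ of infinite projective dimension with finitely generated total homology.

\begin{cor}\label{cor:dominant}
Over a dominant local ring, the Betti numbers of every finitely generated module are eventually non-decreasing, and the dimensions of its syzygies are eventually constant.
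\end{cor}

\begin{proof}
We may assume that the module has infinite projective dimension. If $R$ is not a complete intersection, apply Proposition \ref{prop:which}(b) and Corollary \ref{cor:syz}. Otherwise the Betti numbers are eventually non-decreasing by \cite{AGP}. In that case $R$ is Cohen--Macaulay, so the high syzygies are non-zero maximal Cohen--Macaulay modules.
\end{proof}

Three examples mark the limits of these statements. The first is Rahmati's example, discussed in \cite{BL}. It shows that early syzygies of a module of maximal growth can have small support.

\begin{ex}
Let $R=k[[u,v]]/(u^2,uv)$ and $M=R/(v)$. Then $\sum\beta_n(k)t^n=(1+t)/(1-t-t^2)$, so $d=1$ and $\rho=(1+\sqrt5)/2$. Since $\Omega_2(M)\cong k$, we have $\alpha(M)=\rho^{-2}>0$. However, $\dim(\Omega_2(M))=0<\dim(R)$.
\end{ex}

Every value of $d$ occurs, and Proposition \ref{prop:which}(c) needs the hypothesis $d=1$.

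\begin{ex}
Let $A=k[u,v]/(u,v)^2$, and let $R$ be the tensor product over $k$ of $d$ copies of $A$. Then $\beta_n(k)=\binom{n+d-1}{d-1}2^n$. The module $M=k\otimes_kA\otimes_k\cdots\otimes_kA$ has $\beta_n(M)=2^n$. For $d\geq2$ it has curvature $\rho=2$, but $\alpha(M)=0$.
\end{ex}

Finally, Theorem \ref{intro:main} does not extend from rings to DG algebras.

\begin{ex}
Let $A$ be the trivial extension of $k$ by a two-dimensional vector space placed in degree $1$, with zero differential. Then $\Ext_A(k,k)$ is a free algebra on two generators of degree $2$, so the Betti numbers of $k$ are $1,0,2,0,4,0,\dots$. The odd deviations vanish and the even ones are unbounded. Thus the conclusions of Lemma \ref{lem:dev} and Proposition \ref{prop:k} both fail for $A$.
\end{ex}

\end{document}
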